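\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem \ref{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\H}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Singularities of two-dimensional minimal sets in three-dimensional
orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Jean Taylor \cite{Taylor}, a soap film in $\R^3$ has only three
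kinds of tangent cones. A soap film in an orbifold is compared only with
symmetric competitors, and other cones appear. In this paper we determine all
of them, for every finite subgroup of $O(3)$. They are the cones dual to the
segment, the regular polygons, the prisms and antiprisms, the Platonic and
Archimedean solids, the square and pentagonal pyramids, and the three cupolas.
\end{abstract}

\section{Introduction}

In \cite{Taylor}, Jean Taylor justified Plateau's laws for the minimal sets of
Almgren \cite{Almgren}. The first step of her work is the list of minimal cones
in $\R^3$: the planes, the cones of type $\mathbb{Y}$ and the cones of type
$\mathbb{T}$. When a symmetry is imposed on a soap film, the film lives in an
orbifold, and it can have other singularities at the points with a nontrivial
isotropy group. To list these singularities is an old problem; see the
collection \cite{SM}, and the paper \cite{Morgan}, where Frank Morgan observed
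that the cones over the edges of the Platonic solids occur when their full
symmetry is imposed.

Apart from such examples, the results we know of concern a single mirror. In
that case one is led to the sliding minimal sets of Guy David \cite{David} in a
half space, the area in the boundary plane being counted with weight $1/2$.
Yangqin Fang \cite{Fang} classified the cones which contain the boundary plane,
and Edoardo Cavallotto \cite{Cavallotto} proved the minimality of several
families of cones which do not. Recently, De Lellis and Glaudo \cite{DG1,DG2}
solved the related problem of cones which contain a straight wire.

Here we solve the problem for all finite subgroups of $O(3)$. We give a
necessary and sufficient condition for a cone to be minimal, and we list the
minimal cones group by group.

We first fix some notation. Let $G$ be a finite subgroup of $O(d)$, where $d=2$
or $3$. We write $G_x$ for the stabilizer of $x$, and $\Fix(G)$ for the space
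of fixed points. Cones, and the open balls denoted by $B$ or $B'$, are centered
at the origin.

\begin{definition}
A \emph{$G$-deformation} in a ball $B$ is a Lipschitz map
$\varphi:\R^d\to\R^d$ which commutes with $G$ and is the identity outside $B$.
A closed $G$-invariant set $E$ of locally finite $\H^{d-1}$ measure is
\emph{$G$-minimal} if
\begin{equation}\label{eq:minimal}
\H^{d-1}(E\cap B)\leq \H^{d-1}(\varphi(E\cap B))
\end{equation}
for every ball $B$ and every $G$-deformation $\varphi$ in $B$.
\end{definition}

Minimal sets are always supposed nonempty and reduced, that is, equal to the
support of their measure. For the trivial group we get Almgren's notion. In
general, a point on a mirror or on a rotation axis can only slide along it. A
Lipschitz map which is defined on an invariant set and commutes with $G$ has an
extension to $\R^d$ with the same properties: take any Lipschitz extension
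$\psi$ and average the maps $g^{-1}\circ\psi\circ g$. So it is enough to define
a deformation on $E\cup(\R^d\setminus B)$.

All polytopes in this paper are convex and have at least two vertices. Let $Q$
be a polytope with vertex set $V$. For $x\in\R^d$, let $F(x)$ be the face of
$Q$ on which $v\mapsto v\cdot x$ is maximal; in particular $F(0)=Q$. We put
\[
X(Q)=\{x\mid \dim F(x)\geq 1\},\qquad U_v=\{x\mid F(x)=\{v\}\}\quad (v\in V).
\]
The $U_v$ are open convex cones, and they are the components of the complement
of $X(Q)$. In $\R^3$, the \emph{dual cone} $X(Q)$ has one flat sheet for each
edge of $Q$, perpendicular to that edge. A segment, an equilateral triangle and
a regular tetrahedron give a plane, a $\mathbb{Y}$ and a $\mathbb{T}$.

\begin{definition}
Let $H$ be a finite group of isometries of a polytope $F$. We say that $F$ is
an \emph{$H$-simplex} if every $H$-invariant function on the vertices of $F$ is
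the restriction of an affine function. We say that a polytope $Q\subset\R^3$ is
\emph{$G$-admissible} if it is $G$-invariant, all its edges have length $1$,
and $F(x)$ is a $G_x$-simplex for every $x\in\R^3$, including $x=0$.
\end{definition}

By averaging affine functions over $H$, one sees that $F$ is an $H$-simplex if
and only if the centroids of its vertex orbits are affinely independent. Our
main result is the following.

\begin{theorem*}
Let $G$ be a finite subgroup of $O(3)$. A cone $X\subset\R^3$ is $G$-minimal if
and only if $X=X(Q)$ for a $G$-admissible polytope $Q$.
\end{theorem*}

The admissible polytopes are listed in Proposition \ref{prop:list}. Taking all
the groups together, we find the segment, the regular polygons, the prisms and
antiprisms with regular faces, the five Platonic and thirteen Archimedean
solids, the square and pentagonal pyramids, and the triangular, square and
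pentagonal cupolas. For example, the cone over the edges of a cube is minimal
for a group of its symmetries exactly when this group contains a rotation of
order $3$. For the cone over the edges of a dodecahedron, the condition is that
the group contains the rotation group of a tetrahedron. For the trivial group
we recover Taylor's list, which is not used in the proof.

In Section \ref{se:blowup} we check that these cones are exactly the blow-up
limits of soap films in Riemannian three-dimensional orbifolds. We do not
discuss uniqueness of blow-up limits or local parameterizations.

Several ideas in the proof come from earlier work. The duality between balanced
nets and polytopes is classical, and was applied to soap films by Sullivan
\cite{Sullivan}. Our competitors are dual to subdivisions of $Q$. In the
special case where a single vertex surrounded by triangles is lowered, this is
the replacement of a face by its medial axis, which is the key step of
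\cite{DG2}. For reflection groups we prove minimality by the paired
calibrations of Lawlor and Morgan \cite{LM} and Brakke \cite{Brakke}, with a
boundary term as in \cite{Cavallotto}. For the other groups we use slicing.

\section{One dimensional minimal cones with a symmetry group}

We start with cones in the plane, because they are the cross sections of two
dimensional cones along their singular rays. In this section $H$ is a finite
subgroup of $O(2)$, and $F$ is an $H$-invariant polygon with sides of length
$1$.

\begin{lemma}\label{le:plane}
If $X(F)$ is $H$-minimal, then $F$ is an $H$-simplex.
\end{lemma}
\begin{proof}
The cone $X(F)$ consists of $k\geq 3$ rays, which we identify with their unit
vectors. Let $a,a'$ be two rays with trivial stabilizers, and suppose that any
two images of $\{a,a'\}$ under $H$ are equal or disjoint. Then
\begin{equation}\label{eq:angle}
\mathrm{Angle}(a,a')\geq 2\pi/3.
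\end{equation}
Otherwise, let $y$ be the Fermat point of the triangle $0aa'$. We map $[0,a]$
onto $[0,y]\cup[y,a]$ and $[0,a']$ onto $[0,y]\cup[y,a']$, keeping the
endpoints fixed, and we do the same for each image of the pair. This is an
$H$-deformation which decreases length.

Suppose that $H$ consists of rotations. If it is transitive on the rays, it is
transitive on the vertices of $F$, and we are done. If not, \eqref{eq:angle}
applies to any two consecutive rays, so $F$ is a triangle.

Suppose now that $H$ contains $n\geq1$ reflections. The mirrors cut the plane
into open chambers of angle $\pi/n$. If these contain no ray, then each $U_v$
contains a chamber, and $H$ is transitive on the vertices. Otherwise, by
\eqref{eq:angle}, two rays in the same chamber make an angle at least $2\pi/3$.
Applying \eqref{eq:angle} to a ray and its mirror image, we also see that a ray
in a chamber makes an angle at least $\pi/3$ with both sides of that chamber.
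Hence $n=1$, and each of the two chambers contains exactly one ray. Then either
$k=3$, or $k=4$ and both halves of the mirror are rays. In the last case the
vertices form two orbits with distinct centroids.
\end{proof}

\begin{lemma}\label{le:polygons}
The polygon $F$ is an $H$-simplex if and only if one of the following holds:
\begin{enumerate}
\item $F$ is a triangle;
\item $H$ is transitive on the vertices of $F$;
\item $F$ is a square, and $H$ is generated by a reflection whose mirror
bisects two sides.
\end{enumerate}
In all these cases $F$ is regular.
\end{lemma}
\begin{proof}
An $H$-simplex has at most $1+\dim\Fix(H)$ vertex orbits. If $H$ is trivial,
we get a triangle. If $\Fix(H)=\{0\}$, there is one orbit, so $F$ is
equiangular and hence regular. If $H$ is generated by a reflection, $F$ is a
triangle or an isosceles trapezoid with equal sides, that is, a square. The
converse is clear.
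\end{proof}

\section{Two dimensional minimal cones and polytopes}

From now on $G$ is a finite subgroup of $O(3)$. In this section we attach a
polytope to each $G$-minimal cone, and we describe its faces.

\begin{lemma}\label{le:dual}
Let $\mathbf V\neq0$ be a two dimensional stationary integral varifold in
$\R^3$ which is a cone and is $G$-invariant. Then its support $X$ is $X(Q)$ for
a $G$-invariant polytope $Q$, and the length of each edge of $Q$ is the
multiplicity of the corresponding sheet.
\end{lemma}
\begin{proof}
The link of $\mathbf V$ is a one dimensional stationary integral varifold in
$\Sp$. By \cite{AA}, it is a finite union of geodesic arcs with constant
multiplicities $m_i$, and at each vertex the unit tangents satisfy
$\sum m_i\tau_i=0$.

Along a path in $\Sp$ which crosses the arcs transversally, add at each
crossing the vector $m_i\nu_i$, where $\nu_i$ is the unit normal to the sheet
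in the direction of the crossing. Around a vertex the total is
$\sum m_i\tau_i$ rotated by $\pi/2$, hence zero. As $\Sp$ is simply connected,
we obtain a vector $v_U$ for each component $U$ of $\R^3\setminus X$, such that
the jump across each sheet is $m_i\nu_i$. These vectors are unique up to a
common translation.

The function $h$ which equals $v_U\cdot x$ on each $\overline U$ is well
defined and continuous. It is convex along almost every line, hence convex. So
$h$ is the support function of $Q=\conv\{v_U\}$. It fails to be differentiable
exactly on $X(Q)$, whence $X=X(Q)$, and the jumps of $\nabla h$ are the edges
of $Q$. If we put the centroid of the vertices at $0$, then $Q$ is invariant by
uniqueness.
\end{proof}

\begin{lemma}\label{le:stationary}
A $G$-minimal set $E\subset\R^3$ is rectifiable and stationary. In particular,
a $G$-minimal cone is $X(Q)$ for a $G$-invariant polytope $Q$ with unit edges.
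\end{lemma}
\begin{proof}
A deformation in a small neighborhood of a point with trivial stabilizer can be
repeated along the orbit of the point. So $E$ is Almgren minimal near such a
point, and therefore rectifiable there \cite[II.3(9)]{Almgren}. The other
points lie in finitely many planes. The first variation of $E$ along a
compactly supported vector field does not change when the field is averaged
over $G$, and the flow of the averaged field consists of $G$-deformations. Thus
$E$ is stationary, and Lemma \ref{le:dual} applies when $E$ is a cone.
\end{proof}

\begin{lemma}\label{le:faces}
Let $Q$ be $G$-invariant with unit edges. If $X(Q)$ is $G$-minimal, then $F(x)$
is a $G_x$-simplex for every $x\neq0$.
\end{lemma}
\begin{proof}
We may assume that $|x|=1$ and $\dim F(x)=2$. Near the open ray through $x$,
the cone $X(Q)$ coincides with $Z+\R x$, where $Z\subset x^\perp$ is the one
dimensional cone dual to $F(x)$. If the lemma fails, Lemma \ref{le:plane} gives
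a $G_x$-deformation $\psi$ of $x^\perp$ in the unit disk, which maps the closed
disk into itself and shortens $Z$ by some $\kappa>0$. Let $\chi$ be equal to
$1$ on $[1,2]$, to $0$ outside $[1-\varepsilon,2+\varepsilon]$, and affine in
between. For $y\in x^\perp$ put
\[
\varphi(y+tx)=y+tx+\chi(t)\bigl(\varepsilon\psi(y/\varepsilon)-y\bigr).
\]
The Lipschitz constant of $\varphi$ is bounded independently of $\varepsilon$,
so $\varphi$ saves an area at least $\kappa\varepsilon-C\varepsilon^2$. It
commutes with $G_x$ and acts in a thin tube, so it can be repeated in disjoint
tubes along the orbit of $x$. For small $\varepsilon$ this contradicts
minimality.
\end{proof}

\section{Subdivisions of a polytope}

We now treat the case $x=0$, which will show that only admissible polytopes can
occur. Let $Q$ be a three dimensional polytope and let $c:V\to\R$. For
$x\in\R^3$, the convex hull of the vertices which maximize $v\cdot x+c(v)$ is
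called a \emph{cell}. The cells are the projections of the upper faces of
\[
\widehat Q=\conv\{(v,c(v))\mid v\in V\}\subset\R^4,
\]
and they form a polyhedral subdivision $\mathcal S(c)$ of $Q$. For an edge
$e=[v,w]$ of $\mathcal S(c)$, the set $S_e$ of those $x$ for which both $v$ and
$w$ are maximal is a two dimensional convex polyhedron perpendicular to $e$.

Suppose that $c$ is affine on each two dimensional face of $Q$. Then the proper
faces of $Q$ are cells. The edges of $\mathcal S(c)$ which are not edges of $Q$
will be called \emph{inner edges}. They lie in no proper face of $Q$, and
therefore the corresponding sets $S_e$ are bounded.

\begin{proposition}\label{prop:competitor}
Let $Q$ be a $G$-invariant three dimensional polytope with unit edges, and let
$c:V\to\R$ be $G$-invariant and affine on each two dimensional face. Suppose
that $\mathcal S(c)$ has an inner edge, and that all its inner edges are longer
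than $1$. Then $X=X(Q)$ is not $G$-minimal.
\end{proposition}
\begin{proof}
Take $R$ so large that $S_e\subset B(0,R)$ for all inner edges. Let $\eta$ be a
smooth radial function with $0\leq\eta\leq1$, $\eta=1$ on $B(0,R)$, $\eta=0$
outside $B(0,R^2)$, and $|\nabla\eta(x)|\leq 2/(|x|\log R)$. Put
\[
\psi_v(x)=v\cdot x+\eta(x)c(v),\qquad g_v=\min_{w\neq v}(\psi_v-\psi_w),\qquad
\widetilde U_v=\{g_v>0\},
\]
and let $\widetilde X$ be the complement of $\bigcup_v\widetilde U_v$. It
coincides with $X$ outside $B(0,R^2)$.

We first retract $\R^3$ onto $\widetilde X$. Since the $U_v$ are convex, we can
choose $d_v\in U_v$ with $d_{gv}=gd_v$ for all $g\in G$. There is $a>0$ with
$(v-w)\cdot d_v\geq a$ for all $w\neq v$. For large $R$, the Lipschitz function
$g_v$ thus increases at a rate at least $a/2$ along $d_v$. So the equation
$g_v(x-td_v)=0$ has a unique solution $t_v(x)$, which is Lipschitz in $x$ and
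positive exactly on $\widetilde U_v$. Hence
\begin{equation}\label{eq:retraction}
\Pi(x)=x-\sum_{v\in V}\max\{t_v(x),0\}\,d_v
\end{equation}
is a Lipschitz retraction onto $\widetilde X$ which commutes with $G$. If $B$
is a large enough ball, the restriction of $\Pi$ to $X$ extends to a
$G$-deformation $\varphi$ in $B$, and
$\varphi(X\cap B)\subset\widetilde X\cap B$.

Next we estimate the area. For an edge $e=[v,w]$ of $\mathcal S(c)$, let
$\widetilde S_e$ be the set where $\psi_v=\psi_w=\max_u\psi_u$. The vertices
which maximize $\psi_u(x)$ are those of the cell defined by $x/\eta(x)$ if
$\eta(x)>0$, and those of $F(x)$ if $\eta(x)=0$. It follows that
$\widetilde X=\bigcup_e\widetilde S_e$, and that $\widetilde S_e=S_e$ when $e$
is inner.

For large $R$, each set $\{\psi_v=\psi_w\}$ is a smooth graph of slope at most
$1$ over $(v-w)^\perp$. Since three vertices are never collinear, three of the
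functions $\psi_u$ agree only along a curve. Let $\nu$ be the unit normal to
$\widetilde S_e$ which points into $\widetilde U_v$. We apply the divergence
theorem to the constant field $v$ in $\widetilde U_v\cap B$ and sum over $v$:
\[
\sum_{e}\int_{\widetilde S_e\cap B}(v-w)\cdot\nu\,d\H^2
=\sum_v\int_{U_v\cap\partial B}v\cdot\frac{x}{|x|}\,d\H^2=\H^2(X\cap B).
\]
The last equality is the same computation for the sets $U_v$. If $e$ is inner,
then $(v-w)\cdot\nu=|v-w|$. If $e$ is an edge of $Q$, then $|v-w|=1$ and $\nu$
has the direction of $v-w+(c(v)-c(w))\nabla\eta$, so that
$(v-w)\cdot\nu\geq1-C|\nabla\eta|^2$. Here and below $C$ does not depend on
$R$. Therefore
\[
\H^2(X\cap B)-\H^2(\widetilde X\cap B)\geq
\sum_{e\text{ inner}}(|v-w|-1)\,\H^2(S_e)
-C\int_{\widetilde X}|\nabla\eta|^2\,d\H^2 .
\]
The sum is positive and independent of $R$. Since
$\H^2(\widetilde X\cap B(0,r))\leq Cr^2$ for all $r$, the integral is at most
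$C/\log R$. So $\varphi$ decreases area when $R$ is large.
\end{proof}

To find a suitable function $c$, we need a fact about \emph{inscribed}
polytopes, that is, polytopes whose vertices lie on a sphere.

\begin{lemma}\label{le:inscribed}
Let $K$ be an inscribed three dimensional polytope.
\begin{enumerate}
\item Any two vertices at the least possible distance are joined by an edge. In
particular, if $K$ has unit edges, nonadjacent vertices are at distance greater
than $1$.
\item If $K$ has unit edges, $P$ is a two dimensional face and $v\notin P$ is a
vertex, then $\dist(v,P)>1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v,w$ be a closest pair of vertices, with midpoint $m$. The closed ball
with diameter $[v,w]$ contains no other vertex. So among the vertices,
$|x-m|^2$ is minimal exactly at $v$ and $w$. On the sphere this function agrees
with an affine function, hence $[v,w]$ is an edge. This proves (1).

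In (2), the faces are inscribed and equilateral, hence regular. We use
cylindrical coordinates $(\rho,\theta,z)$ in which $K\subset\{z\geq0\}$ and $P$
is a $k$-gon in $\{z=0\}$ centered at $0$. Its circumradius is
$R=1/(2\sin(\pi/k))$. The center $o$ of the sphere lies on the axis, at some
height $t$.

\emph{Case 1: $t\geq0$.} The coordinates of $v$ satisfy
$\rho^2+z^2=R^2+2tz\geq R^2$. If $p$ is the vertex of $P$ nearest to $v$, then
by (1)
\[
1\leq|v-p|^2\leq z^2+(\rho-R)^2+2\rho R\Bigl(1-\cos\frac\pi k\Bigr)
\leq z^2+(\rho-R)^2+\frac{\rho}{3R}.
\]
Suppose that $\dist(v,P)\leq1/2$. If $\rho\geq R$, then
$z^2+(\rho-R)^2\leq1/4$ and $\rho\leq2R$, so the right side is at most
$1/4+2/3<1$. If $\rho<R$, then $(R-\rho)^2\leq R^2-\rho^2\leq z^2\leq1/4$, and
the right side is at most $1/2+1/3<1$. Both are impossible.

\emph{Case 2: $t<0$.} If $o$ is not strictly on the inner side of a face, the
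center of that face is the point of $K$ nearest to $o$. So $o$ is strictly on
the inner side of all faces other than $P$.

At each vertex $w$, project the faces at $w$ orthogonally along the line $ow$.
Every edge at $w$ has the same component $\lambda\in(0,1)$ along $o-w$, and
$\lambda$ does not depend on $w$. The angle $\gamma_j=\pi-2\pi/j$ of a
$j$-gonal face projects to an angle $a_j$ with
\[
\cos a_j=\frac{\cos\gamma_j-\lambda^2}{1-\lambda^2}.
\]
Thus $\gamma_j<a_j<\pi$, and $a_j$ increases strictly with $j$. By the position
of $o$, the projected angles at a vertex $w\notin P$ add up to $2\pi$, while at
a vertex $w\in P$ those of the faces other than $P$ add up to $a_k<\pi$. So
each vertex of $P$ lies in exactly two other faces, a triangle and a $j$-gon
with $j\leq5$. As $a_3+a_j=a_k$, the number $j$ is the same for all the
vertices of $P$.

If $j=5$, take a triangle adjacent to $P$. Its third vertex also lies in two
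pentagons. Since the face angles there add up to less than $2\pi$, it lies in
at most one further face, which is a triangle. The projected angles then add up
to at most $2(a_3+a_5)<2\pi$, which is impossible.

If $j=3$, then $\gamma_k<2\gamma_3$, so $k\leq5$, and the third edge at a
vertex of $P$ has a horizontal projection of length $1/(2\sin(\pi/k))$. If
$j=4$, triangles and squares alternate around $P$ and
$\gamma_k<\gamma_3+\gamma_4$, so $k\in\{4,6,8,10\}$; the projection now has
length $1/(2\sin(2\pi/k))$. In both cases the length is at most
$1/(2\sin(\pi/5))<\sqrt3/2$, so the edge ends at a height greater than $1/2$. A
lowest vertex outside $P$ has a lower neighbor, which lies in $P$. Hence all
the vertices outside $P$ have height greater than $1/2$.
\end{proof}

\begin{proposition}\label{prop:necessary}
Every $G$-minimal cone in $\R^3$ is $X(Q)$ for a $G$-admissible polytope $Q$.
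\end{proposition}
\begin{proof}
By Lemmas \ref{le:stationary} and \ref{le:faces}, it remains to show that $Q$
is a $G$-simplex. If $\dim Q\leq2$, then $Q=F(x)$ for some $x\neq0$, and this
is clear. So let $\dim Q=3$. By Lemma \ref{le:faces}, every invariant function
on $V$ is affine on each two dimensional face.

We first take $c(v)=|v|^2$. The cell defined by $x=-2y$ is spanned by the
vertices farthest from $y$, so all cells are inscribed. Suppose that there are
inner edges, and let $e=[v,w]$ be a shortest one, with midpoint $m$. The points
$y$ from which $v$ and $w$ are both farthest form a compact polygon $Y$. Let
$y$ be a vertex of $Y$ at maximal distance from $m$, and let $K\supset e$ be
the three dimensional cell which it defines. The points $y+\varepsilon(y-m)$,
$\varepsilon>0$, are not in $Y$. So for some vertex $u$ of $K$, the affine
function
\[
y'\mapsto|u-y'|^2-|v-y'|^2,
\]
which vanishes at $y$, is positive at these points. It is then negative at $m$,
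that is, $|u-m|<|v-m|$, and so $|u-v|<|v-w|$. By Lemma \ref{le:inscribed}(1),
$K$ has an edge shorter than $e$. That edge is not inner, so it has length $1$.
Thus all inner edges are longer than $1$, and Proposition \ref{prop:competitor}
contradicts minimality.

So this subdivision has no inner edge, and its cells are inscribed polytopes
whose edges are edges of $Q$. We claim that
\begin{equation}\label{eq:far}
|v-w|>1\quad\text{for any two nonadjacent vertices $v,w$ of $Q$.}
\end{equation}
If $v$ and $w$ lie in a common cell, this is Lemma \ref{le:inscribed}(1).
Otherwise, choose three dimensional cells $K$ and $K'$ which meet $[v,w]$ in
nondegenerate segments $[v,p]$ and $[p',w]$. The point $p$ lies in a two
dimensional face of $K$ which does not contain $v$. So $|v-p|>1/2$ by Lemma
\ref{le:inscribed}(2), and likewise $|w-p'|>1/2$. The two segments do not
overlap, for otherwise the face $K\cap K'$ of $K$ would contain an interior
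point of $[v,p]$, hence also $v$. This proves \eqref{eq:far}.

Now suppose that some invariant function $c$ on $V$ is not affine. Then
$\widehat Q$ is four dimensional. Its graph contains a subdivision of the
complete graph on five vertices \cite[Section 11.1]{Grunbaum}, whereas the
graph of $Q$ is planar. So some edge of $\widehat Q$ does not project to an
edge of $Q$. This edge is not vertical, so it is an upper or a lower face of
$\widehat Q$. Hence $\mathcal S(c)$ or $\mathcal S(-c)$ has an inner edge. By
\eqref{eq:far} and Proposition \ref{prop:competitor}, this again contradicts
minimality.
\end{proof}

We close the section with the list of admissible polytopes. We use the
Schoenflies notation for the finite subgroups of $O(3)$; see \cite{Cromwell}
for this and for the names of the solids. The axis of a prism, antiprism,
pyramid or cupola is the principal axis of the group. We speak of $n$-prisms
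for $n\geq3$, $n$-antiprisms for $n\geq2$, $n$-pyramids for $3\leq n\leq5$ and
$n$-cupolas for $2\leq n\leq5$; an entry of the table is absent outside these
ranges. The $2$-antiprism is a tetrahedron, the $3$-antiprism is an octahedron,
and the $2$-cupola is a triangular prism lying on a square face. A star means
that the mirrors bisect the sides of the base.

\begin{proposition}\label{prop:list}
An invariant unit segment is always $G$-admissible. An invariant polygon with
unit sides and normal vector $x$ is $G$-admissible if and only if it is as in
Lemma \ref{le:polygons} for $H=G_x$. The three dimensional $G$-admissible
polytopes are the following solids with regular faces, where $n\geq2$.
\begin{center}\upshape
\begin{tabular}{l|p{0.74\textwidth}}
$G$ & $Q$\\ \hline
trivial & tetrahedron\\
$C_s$ & tetrahedron, square pyramid$^*$, triangular prism with bases parallel
to the mirror\\
$C_n$ & $n$-pyramid, $n$-antiprism\\
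$C_{nv}$ & $n$-pyramid, $2n$-pyramid$^*$, $n$-antiprism, $n$-prism,
$2n$-prism$^*$, $n$-cupola\\ \hline
$C_i$ & none\\
$S_{2n}$, $D_n$ & $n$-antiprism\\
$C_{nh}$ & $n$-prism\\
$D_{nd}$ & $n$-antiprism, $2n$-prism$^*$\\
$D_{nh}$ & $n$-prism, $2n$-prism$^*$\\ \hline
$T$ & tetrahedron, octahedron, icosahedron\\
$O$ & cube, octahedron, cuboctahedron, snub cube\\
$I$ & dodecahedron, icosahedron, icosidodecahedron, snub dodecahedron\\
$T_h$ & cube, octahedron, icosahedron, rhombicuboctahedron\\
$T_d$ & tetrahedron, octahedron, their truncations, cuboctahedron\\
$O_h$ & cube, octahedron, cuboctahedron, their truncations,
rhombicuboctahedron\\
$I_h$ & dodecahedron, icosahedron, icosidodecahedron, their truncations,
rhombicosidodecahedron
\end{tabular}
\end{center}
\end{proposition}
\begin{proof}
The first two assertions are immediate. Let $Q$ be admissible of dimension $3$.
It has at most $1+\dim\Fix(G)$ vertex orbits. Since invariant indicator
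functions on $V$ are affine,
\begin{equation}\label{eq:orbitface}
\text{every union of vertex orbits is the vertex set of a face of $Q$.}
\end{equation}

For the trivial group, $Q$ is a simplex. For $C_s$ there are three orbits, each
a point of the mirror or an edge perpendicular to it. According as one, two or
three of them are edges, we get the three solids of the table.

For $C_n$ and $C_{nv}$ there are two orbits, in different horizontal planes.
Each spans a point, a regular $n$-gon (a segment if $n=2$), or, for $C_{nv}$
only, a regular $2n$-gon whose sides are bisected by the mirrors. For $C_{nv}$
the vertices of an $n$-gon lie on the mirrors, and the possible pairs give
exactly the solids of the table. For $C_n$ the lateral faces have trivial
stabilizers, so they are equilateral triangles; this leaves the pyramid and the
antiprism.

In all other cases $\Fix(G)=\{0\}$, so there is one orbit. For $C_i$ it spans a
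segment. For $S_{2n}$, $D_n$, $C_{nh}$, $D_{nd}$ and $D_{nh}$, it consists of
two congruent orbits of the subgroup $C_n$ or $C_{nv}$. As the faces are
regular, $Q$ is a prism or an antiprism. The action of the remaining elements
gives the table, except that $D_n$ also acts transitively on the $n$-prism.
This pair is excluded by Lemma \ref{le:polygons}, applied to a lateral square.

For the last seven groups, $Q$ has regular faces and a vertex transitive
symmetry group containing $T$. So it is a Platonic or an Archimedean solid
\cite{Cromwell}. For $T$, $O$ and $I$, Lemma \ref{le:polygons} says that a face
with $k\geq4$ sides is perpendicular to an axis of order $k$, which leaves the
solids of the table. For $T_h$, stabilizers of nonzero vectors have order at
most $4$, so the faces are triangles and squares. Besides the four listed
solids this allows only the cuboctahedron, which is excluded because the
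mirrors of $T_h$ cut its squares along the diagonals. For $T_d$, $O_h$ and
$I_h$, the vertex which lies in a closed chamber is at distance $0$ or $1/2$
from each of the three mirrors bounding it. This is Wythoff's construction, and
it gives the last three rows.

Conversely, the solids of the table are $G$-simplices, and their faces satisfy
Lemma \ref{le:polygons}.
\end{proof}

\section{Minimality of the dual cones I}

In this section and the next one, $Q$ is a $G$-invariant polytope with unit
edges, $X=X(Q)$, $\varphi$ is a $G$-deformation in a ball $B$, and
$E=\varphi(X)$. The set $E$ is closed, invariant and rectifiable. Since
\eqref{eq:minimal} for a larger ball implies \eqref{eq:minimal} for $B$, we may
assume that the points which move, and their images, lie in a compact subset of
$B$. We have to prove that
\[
\H^2(E\cap B)\geq\H^2(X\cap B).
\]
A union of components of $\R^3\setminus E$ has its boundary in $E$, so it has
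locally finite perimeter. We refer to \cite{AFP} for reduced boundaries,
denoted by $\partial^*$, and for traces and slices of such sets.

\begin{lemma}\label{le:degree}
\begin{enumerate}
\item The sets $U_v\setminus B$, $v\in V$, lie in distinct components $E_v$ of
$\R^3\setminus E$, and $gE_v=E_{gv}$ for $g\in G$.
\item If $g\in G$ is a rotation which fixes no vertex of $Q$, then no component
of $\R^3\setminus E$ is invariant under $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\varphi$ is proper and $\varphi(\partial U_v)\subset E$. So the degree
$\chi_v(y)=\deg(\varphi,U_v,y)$ is defined and locally constant on
$\R^3\setminus E$. We have $\sum_v\chi_v=1$ and $\chi_{gv}(gy)=\chi_v(y)$.
Outside $B$, $\chi_v$ is the indicator function of $U_v$, and (1) follows. In
(2), all the orbits of $g$ in $V$ have the same size $k\geq2$. On a component
invariant under $g$ we would have $\chi_{gv}=\chi_v$, and $k$ would divide
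$\sum_v\chi_v=1$.
\end{proof}

Suppose now that $G$ is generated by reflections, or is trivial. Let $\Omega$
be a closed chamber; its two dimensional faces are called walls. Recall that
every orbit meets $\Omega$ exactly once, and that for $x,v\in\Omega$ we have
$gv\cdot x\leq v\cdot x$, with equality only if $gv\in G_xv$.

\begin{proposition}\label{prop:reflection}
Let $G$ and $\Omega$ be as above, and let $Q$ be a $G$-simplex with unit edges.
Suppose that some vertex $v_0\in\Omega$ lies on every wall which contains a
vertex of $Q$. Then $X(Q)$ is $G$-minimal.
\end{proposition}
\begin{proof}
Put $V_0=V\cap\Omega$. Let $W$ be a wall, $\sigma$ its reflection, and
$v\in V_0\setminus W$. Taking $x$ in the relative interior of $W$, we see that
$[v,\sigma v]$ is a face of $\conv(Gv)$, hence an edge of $Q$ by
\eqref{eq:orbitface}. So $v$ is at distance $1/2$ from the plane of $W$. If
$v,w\in V_0$ are distinct, the face $\conv(Gv\cup Gw)$ has an edge which joins
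the two orbits, so $|v-w|\leq1$.

A wall $W$ which contains no vertex is contained in $E$. Indeed, for $x\in W$
the face $F(x)$ contains some $v\in V_0$ together with $\sigma v\neq v$, so
$W\subset X$. The maps $(1-t)\id+t\varphi$ preserve the plane of $W$ and the
lines which contain the sides of $W$, because these are intersections of
mirrors. So $\varphi|_W$ has degree $1$ at the interior points of $W$, and
$W\subset\varphi(W)$.

For $v\in V_0\setminus\{v_0\}$ let $A_v=E_v\cap\operatorname{int}\Omega$, and
let $A_{v_0}$ be the rest of $\operatorname{int}\Omega\setminus E$. Outside $B$
we have $A_v=U_v\cap\operatorname{int}\Omega$. We claim that
\[
\overline{A_v}\cap W\subset E\quad\text{whenever }v\notin W.
\]
For $v=v_0$, the wall $W$ contains no vertex, so $W\subset E$. For $v\neq v_0$,
a point of $\overline{A_v}\cap W\setminus E$ would lie in both $E_v$ and
$\sigma E_v=E_{\sigma v}$, contrary to Lemma \ref{le:degree}.

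We apply the divergence theorem to the constant field $v$ in $A_v\cap B$, and
sum over $v\in V_0$. The interface between $A_v$ and $A_w$ lies in $E$, and
contributes at most $|v-w|\leq1$ per unit area. The part of $\partial^*A_v$ on
a wall $W$ contributes nothing if $v\in W$; otherwise it lies in $E$, and
contributes $1/2$ per unit area. Thus
\begin{align*}
\sum_{v\in V_0}\int_{U_v\cap\Omega\cap\partial B}v\cdot\frac{x}{|x|}\,d\H^2
&\leq\H^2(E\cap B\cap\operatorname{int}\Omega)
+\frac12\H^2(E\cap B\cap\partial\Omega)\\
&=\frac1{|G|}\H^2(E\cap B).
\end{align*}
For $E=X$ there is equality, because each sheet is perpendicular to a unit
edge. The left side does not depend on $E$, and the result follows.
\end{proof}

\section{Minimality of the dual cones II}

We turn to the groups which are not generated by reflections. Given an axis
through $0$, we use cylindrical coordinates $(\rho,\theta,z)$ around it. We
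write $e_\theta$ for the unit angular vector, and $\Gamma_{\rho,z}$ for the
circle with coordinates $\rho$ and $z$. For a rectifiable set $S$ with unit
normal $\nu$, the area formula gives
\begin{equation}\label{eq:circles}
\int_S|\nu\cdot e_\theta|\,d\H^2=\iint\#(S\cap\Gamma_{\rho,z})\,d\rho\,dz.
\end{equation}
Suppose that $G$ contains a rotation of order $n\geq2$ around this axis, and
that no vertex of $Q$ lies on the axis. By Lemma \ref{le:degree}(2) every
circle $\Gamma_{\rho,z}$ meets $E$, and so by symmetry
\begin{equation}\label{eq:npoints}
\#(E\cap\Gamma_{\rho,z})\geq n.
\end{equation}

\begin{lemma}\label{le:circles}
The cone $X(Q)$ is $G$-minimal in the following cases:
\begin{enumerate}
\item $G=C_n$ and $Q$ is a regular $n$-gon perpendicular to the axis;
\item $G=C_{nh}$ and $Q$ is the $n$-prism;
\item $G=T_h$ and $Q$ is the rhombicuboctahedron.
\end{enumerate}
\end{lemma}
\begin{proof}
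In case (1), $X$ consists of $n$ half planes bounded by the axis, and the
result follows from \eqref{eq:circles} and \eqref{eq:npoints}. In case (2), $X$
is the union of these half planes and the mirror. The map $\varphi$ sends the
mirror into itself with degree $1$, so $E$ contains the mirror. We apply
\eqref{eq:circles} and \eqref{eq:npoints} to the rest of $E$.

In case (3), $X$ consists of the three mirrors and of three sectors in each
octant, which join the diagonal of the octant perpendicularly to its walls. As
before, $E$ contains the mirrors. In each octant we apply \eqref{eq:circles}
and \eqref{eq:npoints}, with $n=3$, inside the inscribed open circular cone.
For $X$ these estimates are equalities, and they account for all the area off
the mirrors.
\end{proof}

\begin{lemma}\label{le:antiprism}
If $Q$ is the $n$-antiprism, $n\geq2$, then $X(Q)$ is $C_n$-minimal.
\end{lemma}
\begin{proof}
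The vertices lie at distance $R=1/(2\sin(\pi/n))$ from the axis. We may assume
that there are a top vertex $v$ at the angle $0$ and a bottom vertex $w$ at the
angle $\pi/n$. In the wedge $0<\theta<\pi/n$, the cone $X$ is a plane with unit
normal $u=w-v$. The images of this sector under $C_{nv}$ form a zigzag surface.
The rest of $X$ consists of $n$ vertical sectors which join the highest rays of
the zigzag to the upper half axis, and $n$ which join its lowest rays to the
lower half axis.

In the wedge we have
\[
u\cdot e_\theta=R\bigl(\sin\theta+\sin(\pi/n-\theta)\bigr)\geq\frac12,
\]
with equality on its two sides. Put $\xi=u-e_\theta/2$ in the wedge, and extend
$\xi$ by the reflections of $C_{nv}$. Since $\xi$ is tangent to the sides of
the wedge, we get a bounded field, locally Lipschitz away from the axis, with
zero divergence. From $|u|=1$ and $|u-e_\theta|^2=2-2u\cdot e_\theta\leq1$ we
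get $|\xi\pm e_\theta/2|\leq1$. Hence, for every unit vector $\nu$,
\begin{equation}\label{eq:pointwise}
\xi\cdot\nu+\frac12|\nu\cdot e_\theta|\leq1.
\end{equation}

Let $A$ be the union of the components $E_{v'}$ over the top vertices $v'$. We
use \eqref{eq:pointwise} on $\partial^*A$, with the outer normal $\nu$, and
$|\nu\cdot e_\theta|\leq1$ on the rest of $E$. By \eqref{eq:circles},
\[
\H^2(E\cap B)\geq\int_{\partial^*A\cap B}\xi\cdot\nu\,d\H^2
+\iint_{\Gamma_{\rho,z}\subset B}N(\rho,z)\,d\rho\,dz,
\]
where
\[
N(\rho,z)=\frac12\#(\Gamma_{\rho,z}\cap\partial^*A)
+\#(\Gamma_{\rho,z}\cap E\setminus\partial^*A).
\]
By the divergence theorem the first integral depends only on
$A\cap\partial B$, so it is the same for $E$ and for $X$.

For almost every circle, $\Gamma_{\rho,z}\cap\partial^*A$ is the jump set of
the indicator function of $A$ on the circle. As $A$ is invariant, this set is
empty or has at least $2n$ points. With \eqref{eq:npoints}, we get $N\geq n$ in
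both cases.

For $X$, the pointwise inequalities are equalities. Moreover $N=n$ almost
everywhere, because a circle crosses either the zigzag $2n$ times or $n$
vertical sectors, but not both. The lemma follows.
\end{proof}

For the pyramids we slice with polygons instead of circles.

\begin{lemma}\label{le:pyramid}
If $Q$ is the $n$-pyramid, $3\leq n\leq5$, then $X(Q)$ is $C_n$-minimal.
\end{lemma}
\begin{proof}
We use Cartesian coordinates $(x,y,z)$. After a translation of $Q$ along the
axis, the apex is $(0,0,b)$ and two vertices of the base are $(a,\pm1/2,0)$,
where $a,b>0$, $a\tan(\pi/n)=1/2$ and $a^2+b^2=3/4$. The wedge
$\Lambda=\{|y|<x\tan(\pi/n)\}$ is a fundamental domain, and
\[
X\cap\Lambda=\bigl(\{bz=ax+|y|/2\}\cup\{y=0,\ bz\leq ax\}\bigr)\cap\Lambda.
\]
Let $J_{x,z}$ be the open segment of $\Lambda$ with coordinates $x$ and $z$.
The images of its closure form a closed polygon. Take $M$ larger than the
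radius of $B$, put $\Lambda_M=\Lambda\cap\{x<M,\ |z|<M\}$, and let
$\mathcal D\supset B$ be the union of the images of $\overline{\Lambda_M}$.

Let $A$ be the union of all invariant components of $\R^3\setminus E$. By Lemma
\ref{le:degree}(1), outside $B$ it coincides with the region $U_v$ of the apex.
Put $\xi=(a,0,-b)$. Since $(a,\pm1/2,-b)$ are unit vectors, we have
$\xi\cdot\nu+|\nu_y|/2\leq1$ for every unit vector $\nu$. The outward flux of
$\xi$ through each side of $\Lambda$ is
$-a\tan(\pi/n)\,dx\,dz=-\frac12\,dx\,dz$. So, if $\tau_\pm(x,z)$ are the traces
of the indicator function of $A$ at the two ends of $J_{x,z}$, the divergence
theorem gives
\[
\int_{\partial^*A\cap\Lambda_M}\xi\cdot\nu\,d\H^2
=c_0+\iint\frac{\tau_++\tau_-}{2}\,dx\,dz.
\]
Here we integrate over $0<x<M$, $|z|<M$, and $c_0$ does not depend on $E$. On
$E\cap\Lambda_M\setminus\partial^*A$ we use $|\nu_y|\leq1$, and we project the
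part of $E$ on one side of $\Lambda$ to the plane $y=0$. This gives
\[
\frac1n\H^2(E\cap\mathcal D)\geq c_0+\iint N(x,z)\,dx\,dz,
\]
where
\[
N=\frac{\tau_++\tau_-}{2}+\frac12\#(J_{x,z}\cap\partial^*A)
+\#(J_{x,z}\cap E\setminus\partial^*A)+\epsilon,
\]
and $\epsilon$ is $1$ or $0$ according as the ends of $J_{x,z}$, which are in
the same orbit, belong to $E$ or not.

We have $N\geq1$ almost everywhere. Indeed, if $J_{x,z}$ meets the open set
$A$, the first two terms add up to at least $1$. If it does not, its closure
meets $E$, since otherwise the polygon would lie in an invariant component. For
almost every such segment $J_{x,z}\cap\partial^*A$ is empty, so the last two
terms add up to at least $1$. For $X$, all the inequalities are equalities and
$N=1$ almost everywhere. Hence
$\H^2(E\cap\mathcal D)\geq\H^2(X\cap\mathcal D)$.
\end{proof}

\begin{lemma}\label{le:polyhedral}
Let $G$ be $T$, $O$ or $I$, and let $Q$ be $G$-admissible and not a
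tetrahedron. Then $X(Q)$ is $G$-minimal.
\end{lemma}
\begin{proof}
Let $\Delta\subset\Sp$ be a fundamental triangle of the reflection group $T_d$,
$O_h$ or $I_h$ which contains $G$. Its angles and sides are at most $\pi/2$.
The quotient $\Sp/G$ is the double of $\Delta$, a sphere with three cone
points, and the folding map $p:\Sp\to\Delta$ is $1$-Lipschitz and
$G$-invariant.

We claim that $X\cap\Sp$ is the union of the $|G|$ images of a set
$L\subset\Delta$, which is a shortest continuum in $\Delta$ containing a set
$P$ of two or three vertices of $\Delta$. If the vertices of $Q$ lie on
rotation axes, then $L$ is the side of $\Delta$ opposite to the corresponding
vertex. By Proposition \ref{prop:list}, there remains for each $G$ one pair
$(G,Q)$ up to isometry, namely the icosahedron, the snub cube or the snub
dodecahedron, on whose vertices $G$ acts freely.

To identify its cone, let $y\in\Delta$ minimize the sum of the distances to the
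three vertices. As the angles of $\Delta$ are less than $2\pi/3$, the point $y$
is interior, and the three arcs from $y$ to the vertices meet at equal angles.
Their union $L$ is a shortest continuum containing the three vertices. The net
$GL$ is balanced, so by Lemma \ref{le:dual} it is the link of $X(Q')$ for an
invariant polytope $Q'$ with unit edges. The complement of $L$ in $\Sp/G$ is a
disk without cone points, so $G$ acts freely and transitively on the vertices
of $Q'$. Each face of $Q'$ is a triangle or has a transitive stabilizer. Hence
$Q'$ is admissible, and $(G,Q')$ is the remaining pair. This proves the claim.
In all cases, no vertex of $Q$ lies on an axis through a point of $P$.

Fix $r>0$, put $Z=\Sp\cap r^{-1}E$, and let $Z'$ be the image of $Z$ in
$\Sp/G$. Suppose that two points of $P$ do not lie in a common component of
$Z'$. Two distinct components of a compact subset of a sphere are separated by
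a Jordan curve in its complement. So there is a Jordan curve which separates
these two points, and which avoids $Z'$ and the three cone points. One of its
two sides contains exactly one cone point, and this point is in $P$. The curve
therefore lifts to a closed curve in $\Sp\setminus Z$ which is invariant under
the rotations about that point. This contradicts Lemma \ref{le:degree}(2).

So $p(Z)$ contains a continuum containing $P$. Every point of $p(Z)$, except
the vertices of $\Delta$, has at least $|G|$ preimages in $Z$. Hence
\[
\H^1(Z)\geq|G|\,\H^1(p(Z))\geq|G|\,\H^1(L)=\H^1(X\cap\Sp).
\]
We multiply by $r$ and integrate, and the coarea formula gives the result.
\end{proof}

\begin{theorem}\label{mainthm}
Let $G$ be a finite subgroup of $O(3)$. A cone $X\subset\R^3$ is $G$-minimal if
and only if $X=X(Q)$ for a $G$-admissible polytope $Q$.
\end{theorem}
\begin{proof}
The condition is necessary by Proposition \ref{prop:necessary}. For the
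converse we go through Proposition \ref{prop:list}. It is enough to prove that
$X(Q)$ is minimal for some subgroup of $G$.

The segment, the triangle and the tetrahedron are covered by Proposition
\ref{prop:reflection} for the trivial group. For another polygon, with normal
vector $x$, we use the subgroup $G_x$. If it consists of rotations, Lemma
\ref{le:circles}(1) applies. If not, it is generated by reflections, and there
is only one vertex orbit or only one wall. So Proposition \ref{prop:reflection}
applies.

Let $\dim Q=3$. The antiprisms are covered by Lemma \ref{le:antiprism}, and the
pyramids for $C_n$ by Lemma \ref{le:pyramid}. For $C_s$, $D_{nh}$, $T_d$, $O_h$
and $I_h$, there is one wall or one vertex orbit, and Proposition
\ref{prop:reflection} applies. It also applies for $C_{nv}$ when $Q$ is not the
antiprism: for a pyramid we take the apex as $v_0$, and for a prism or a cupola
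at most one wall contains a vertex. The prism for $D_{nd}$ is already
admissible for $C_{nv}$. The group $C_{nh}$ is treated in Lemma
\ref{le:circles}(2), and the groups $T$, $O$, $I$ in Lemma \ref{le:polyhedral}.
Finally, for $T_h$, the octahedron and the icosahedron are admissible for $T$,
the cube is admissible for $D_{2h}$, and the rhombicuboctahedron is treated in
Lemma \ref{le:circles}(3).
\end{proof}

\section{Blow-up limits of minimal sets in orbifolds}\label{se:blowup}

In normal coordinates, a neighborhood of a point in a smooth Riemannian
three-dimensional orbifold is $U/G$. Here $U\subset\R^3$ is a ball centered at
$0$, $G\subset O(3)$ is the isotropy group, and $U$ carries a smooth invariant
metric $\mathbf g$ which is Euclidean at $0$. By a soap film we mean a set
whose lift $E\subset U$ is reduced, relatively closed and of locally finite
area, and satisfies \eqref{eq:minimal} for the area of $\mathbf g$ whenever
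$\overline B\cup\varphi(\overline B)\subset U$. Each cone of Theorem
\ref{mainthm} is itself a soap film in $\R^3/G$. We show that there are no
other blow-up limits.

\begin{proposition}
Let $E$ be as above, with $0\in E$, and let $r_k\to0$. There is a
$G$-admissible polytope $Q$ such that, along a subsequence, the sets
$E_k=r_k^{-1}E$ converge to $X(Q)$ locally in Hausdorff distance, and their
area measures converge to that of $X(Q)$.
\end{proposition}
\begin{proof}
The proof of Lemma \ref{le:stationary} shows that $E$ is rectifiable and
stationary for $\mathbf g$; the rectifiability theorem of \cite{Almgren} allows
a multiplicative constant in the comparison of areas. By the monotonicity
formula and the compactness theorem for integral varifolds \cite{Allard}, a
subsequence of the $E_k$ converges to a stationary integral cone
$\mathbf V\neq0$, and the $E_k$ converge to its support $X$ locally in
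Hausdorff distance. By Lemma \ref{le:dual}, $X$ is the dual cone of an
invariant polytope. So formula \eqref{eq:retraction}, with $c=0$, gives a
Lipschitz retraction $\Pi$ of $\R^3$ onto $X$ which commutes with $G$; that
construction needs no assumption on the dimension or the edge lengths.

Let $\varphi$ be a $G$-deformation in $B=B(0,R)$, let $\delta>0$, and put
$B'=B(0,R+2\delta)$. Let $\zeta$ be a radial cutoff function with $\zeta=1$ on
$B(0,R+\delta)$, $\zeta=0$ outside $B'$ and $|\nabla\zeta|\leq2/\delta$. Put
$\psi=\id+\zeta(\Pi-\id)$. For large $k$ we have $|\Pi-\id|<\delta$ on
$E_k\cap B'$. Then $\psi$ is $C$-Lipschitz on this set, with $C$ independent of
$\delta$. It maps $E_k\cap B(0,R+\delta)$ into $X\cap B'$, and the rest of
$E_k\cap B'$ outside $B$. We use $\varphi\circ\psi$ as a competitor. Since the
rescaled metrics converge to the Euclidean one, we get
\[
(1-o(1))\,\H^2(E_k\cap B')\leq\H^2(\varphi(X\cap B'))
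+C^2\,\H^2\bigl(E_k\cap B'\setminus B(0,R+\delta)\bigr).
\]
We let $k\to\infty$ and then $\delta\to0$, and obtain
$\|\mathbf V\|(B)\leq\H^2(\varphi(X\cap B))$. The choice $\varphi=\id$ shows
that $\mathbf V$ has multiplicity one, and then the inequality says that $X$ is
$G$-minimal. We conclude by Theorem \ref{mainthm}.
\end{proof}

\end{document}
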